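\documentclass[10pt]{amsart}
\usepackage{mathptmx,amsmath,amssymb,amsthm}

\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\MM}{M}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

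\title{Optimal effective rigidity for arithmetic hyperbolic 2-- and 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two incommensurable arithmetic hyperbolic 2-- or 3--orbifolds of volume at most $V$ are distinguished by a geodesic length of size $O(\log V)$. This is optimal up to the implied constant. It improves a theorem of Linowitz, McReynolds, Pollack and Thompson, whose cutoffs grow faster than exponentially in $V$, and in dimension three it uses real lengths in place of complex lengths. We also treat pairs of closed manifolds of which only one is assumed to be arithmetic. There the logarithmic bound is false, and the optimal cutoff for lengths (complex lengths in dimension three) has order $V$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Inverse problems}

The lengths of the primitive closed geodesics of a finite volume hyperbolic manifold form its \textbf{length set} or, when counted with multiplicity, its \textbf{length spectrum}. In dimension three one may also record the angle of rotation about each geodesic, which gives the \textbf{complex} length set and spectrum. For arithmetic manifolds these invariants determine the commensurability class. Reid \cite{Reid} proved this for the lengths of surfaces and the complex lengths of 3--manifolds, and his argument needs only one of the two manifolds to be arithmetic. Chinburg--Hamilton--Long--Reid \cite{CHLR} showed that among arithmetic 3--manifolds the real lengths suffice, even up to rational multiples. Prasad--Rapinchuk \cite{PR} treated many other locally symmetric spaces.

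\textbf{Question 1.} \textsl{If two arithmetic hyperbolic 2-- or 3--manifolds have volume at most $V$, how far must their length sets agree to force commensurability?}

Linowitz--McReynolds--Pollack--Thompson \cite[Thm 1.1]{LMPT} gave the first answer. For compact manifolds they obtained the cutoffs
\[ c_1\exp\left(c_2V^{130}\log V\right) \qquad\text{and}\qquad c_3\exp\left((\log V)^{\log V}\right), \]
the first for lengths on surfaces and the second for complex lengths on 3--manifolds. We know of no later improvement. In the other direction, Futer--Millichap \cite{FM} built incommensurable 3--manifolds whose spectra agree up to a length proportional to their volume. Both members of their pairs are non-arithmetic, and Reid's theorem suggests an intermediate problem.

\textbf{Question 2.} \textsl{What is the answer to Question 1 if only one of the manifolds is assumed to be arithmetic?}

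\subsection{Main results: Effective rigidity}

All manifolds and orbifolds are orientable. Two of them are commensurable if they have isometric finite covers. Throughout, $d\in\{2,3\}$ and $V\geq 3$.

\subsubsection{Two arithmetic manifolds}

The answer to Question 1 is $\log V$, up to a constant factor.

\begin{thm}\label{thm:main}
There is an absolute, effectively computable constant $C$ with the following property. If $M_1,M_2$ are incommensurable arithmetic hyperbolic $d$--orbifolds of volume at most $V$, then one of them has a closed geodesic whose length is at most $C\log V$ and is not a rational multiple of the length of any closed geodesic of the other.
\end{thm}

Thus arithmetic orbifolds whose length sets agree up to $C\log V$ are commensurable. The theorem allows cusps and non-congruence groups, and it is uniform in the trace field. The systole estimates of Buser--Sarnak \cite{BuserSarnak} and Katz--Schaps--Vishne \cite{KSV} show that only the constant can be improved.

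\begin{prop}\label{prop:sharp}
For all large $V$ there are incommensurable closed arithmetic hyperbolic $d$--manifolds of volume at most $V$, neither of which has a closed geodesic shorter than $\frac{4}{3(d-1)}\log V-O(1)$.
\end{prop}

We outline the proof of Theorem \ref{thm:main}. The method of \cite{LMPT} is to choose a quadratic extension of the trace field that distinguishes the two quaternion algebras, find a unit in it, and raise that unit to a power lying in the lattice. Both the regulator and the power can be very large. We do not choose the extension in advance. We prescribe its behavior at no more than four primes and produce a short geodesic with that behavior directly. In dimension three we must also recover the trace field from a real length. We do this with a root system formed from the Galois conjugates of an eigenvalue. The required genericity can be imposed at primes above $2$, so the Chebotarev density theorem is never used.

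\subsubsection{One arithmetic manifold}

The answer to Question 2 is $V$, again up to a constant factor.

\begin{thm}\label{thm:one}
There are absolute constants $C,c>0$ such that the following hold, where lengths are taken to be complex if $d=3$.
\begin{enumerate}
\item Let $M_1,M_2$ be closed hyperbolic $d$--manifolds of volume at most $V$, with $M_1$ arithmetic. If their length sets agree for all geodesics of length at most $CV$, then $M_2$ is arithmetic and commensurable with $M_1$.
\item For arbitrarily large $V$ there are closed hyperbolic $d$--manifolds $M_1,M_2$ of volume $V$, with $M_1$ arithmetic and $M_2$ non-arithmetic, whose length spectra agree for all geodesics of length at most $cV$.
\end{enumerate}
\end{thm}

We do not determine the best constants in these theorems, nor whether real lengths suffice in Theorem \ref{thm:one}(1) when $d=3$.

\subsection{Main tool: Short geodesics with prescribed splitting}

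The following result is stated in the notation of \S\ref{sec:background}.

\begin{thm}\label{thm:local}
Let $\Gamma$ be an arithmetic Fuchsian or Kleinian group of covolume at most $V$, with trace field $k$ and quaternion algebra $B$. Let $\Sigma$ be a finite non-empty set of primes of $k$. For each $\pp\in\Sigma$ let $a_\pp\in k_\pp^\times$, and assume that $a_\pp$ is not a square if $\pp\in\Ram_f(B)$. Then there is a loxodromic $\gamma\in B^1$ with image in $\Gamma$ such that
\[ \tr^2\gamma-4\in a_\pp k_\pp^{\times2}\ \text{ for all }\pp\in\Sigma, \qquad \ell(\gamma)\ll\sum_{\pp\in\Sigma}\log(V\abs{\pp}). \]
\end{thm}

Local conditions are also the way suitable elements are found in \cite{CHLR}, \cite{LMPT} and \cite{PR}. The new point is the length bound. The group $\Gamma$ may have a very small spectral gap, so we use only the gap of congruence groups, and we pass to $\Gamma$ by the pigeonhole principle inside a $\pp$--adic torus.

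\subsection{Layout}

Section \ref{sec:background} fixes notation and collects known results. Theorem \ref{thm:local} is proved in \S\ref{sec:geometric}, and \S\ref{sec:algebraic} contains the Galois theory of real lengths. Theorem \ref{thm:main} and Proposition \ref{prop:sharp} are proved in \S\ref{sec:main}, and Theorem \ref{thm:one} in \S\ref{sec:one}.

\section{Background}\label{sec:background}

\paragraph*{\textbf{Notation}}
\begin{itemize}
\item $k\subset\C$ is a number field with integers $\calO_k$, degree $n_k$, absolute discriminant $d_k$ and class number $h_k$. Its complex conjugate is $\bar k$, and $k^+=k\cap\R$. The norm of an ideal $I$ is $\abs{I}$. Primes are finite.
\item $B/k$ is a quaternion algebra with reduced norm $\nr$, reduced trace $\tr$ and set of ramified primes $\Ram_f(B)$. For an order $\calE$, the group of elements of norm one is $\calE^1$, and $\calE^1(I)=\{x\in\calE^1: x-1\in I\calE\}$. The letter $P$ denotes the image modulo scalars.
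\item Loxodromic elements include hyperbolic ones. For such a $\gamma$ of determinant one, $\lambda_\gamma$ is the eigenvalue with $\abs{\lambda_\gamma}>1$, and $\ell(\gamma)=2\log\abs{\lambda_\gamma}$. We put $\delta_\gamma=\tr^2\gamma-4$ and $k_\gamma=k(\lambda_\gamma)=k(\sqrt{\delta_\gamma})$.
\item Implied constants are absolute. In \S\S\ref{sec:background}--\ref{sec:main} they are effectively computable.
\end{itemize}

\subsection{Algebraic}

A general reference is \cite{MR}. An arithmetic lattice $\Gamma$ in $\PSL(2,\R)$ or $\PSL(2,\C)$ has an invariant trace field $k\subset\C$ and an invariant quaternion algebra $B\subset\MM(2,\C)$. It lies in $PB^\times$ and is commensurable with $P\calE^1$ for every order $\calE\subset B$. Call an embedding of $k$ \textbf{auxiliary} if it is neither the identity nor complex conjugation. All auxiliary embeddings are real, and $B$ is ramified at each of them. The field $k$ is real if $d=2$ and non-real if $d=3$. Two arithmetic orbifolds are commensurable if and only if they have the same field and isomorphic algebras, possibly after one lattice is replaced by its complex conjugate \cite[\S8.4]{MR}.

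When $d=3$, a non-real element of $k$ is moved by every non-identity embedding, so it generates $k$. Hence $k^+$ contains every proper subfield of $k$.

\begin{lem}\label{lem:basic}
Let $\gamma\in\calE^1$ be loxodromic.
\begin{enumerate}
\item If $\sigma$ is auxiliary, then $\sigma(\tr\gamma)\in(-2,2)$. So all conjugates of $\lambda_\gamma$ other than $\lambda_\gamma^{\pm1},\bar\lambda_\gamma^{\pm1}$ have modulus one.
\item The extension $k_\gamma/k$ is quadratic, no prime of $\Ram_f(B)$ splits in it, and $k_{\gamma^j}=k_\gamma$ for $j\geq1$.
\item If $d=2$, or if $\tr\gamma\notin\R$, then $\Q(\tr\gamma)=k$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $B$ is ramified at $\sigma$. Suppose that $\lambda_\gamma^j\in k$. It is a unit of infinite order, so $k$ has an auxiliary embedding. By (1) this embedding sends $\lambda_\gamma^j$ to $\pm1$, which is absurd. Thus $k_{\gamma^j}=k_\gamma\cong k[\gamma]$ is a quadratic subfield of $B$, and (2) follows. In (3), only the identity embedding fixes $\tr\gamma$.
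\end{proof}

\subsection{Geometric}

The next lemma is a variant of the estimates in \cite[\S3]{BGLS}.

\begin{lem}\label{lem:size}
Let $\Gamma$ be arithmetic of covolume at most $V$. There is an Eichler order $\calE\subset B$ of square-free level such that $g^2\in P\calE^1$ for all $g\in\Gamma$, and such that each of
\[ 2^{n_k},\qquad \prod_{\pp\in\Ram_f(B)}\abs{\pp},\qquad \covol(P\calE^1),\qquad [P\calE^1:\Gamma\cap P\calE^1] \]
is at most $V^{O(1)}$.
\end{lem}

\begin{proof}
Write $n=n_k$. The bound $n\ll\log V$ is due to Chinburg--Friedman \cite[Lemma 4.3]{CF}; see also \cite[Lemma 3.1]{BGLS}. By Borel \cite{Borel} (see \cite[Ch 11]{MR}), $\Gamma$ lies in the lattice $\Gamma^*$ given by the normalizer of an Eichler order $\calE$ of square-free level. Let $T$ be the set of primes that ramify in $B$ or divide the level. Borel's volume formula reads
\begin{equation}\label{eq:borel}
\covol(P\calE^1)=b_d\,(4\pi^2)^{-n}d_k^{3/2}\zeta_k(2)\prod_{\pp\in T}(\abs{\pp}\mp1),
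\end{equation}
with $b_2=8\pi$, $b_3=4\pi^2$, and the minus sign at the ramified primes.

The reduced norm embeds $\Gamma^*/P\calE^1$ in the group of classes in $k^\times/k^{\times2}$ having even valuation outside $T$. This quotient therefore has exponent at most $2$ and order at most $2^{n+\#T}h_k$. By Minkowski's bound, $h_k$ is at most the number of ideals of norm at most $d_k^{1/2}$, so $h_k\leq\zeta_k(2)d_k$. Hence
\[ V\geq\covol(\Gamma^*)\geq e^{-O(n)}d_k^{1/2}\prod_{\pp\in T}\frac{\abs{\pp}-1}{2}\geq e^{-O(n)}\Big(d_k\prod_{\pp\in T}\abs{\pp}\Big)^{1/2}. \]
The last step uses that $(q-1)/2\geq q^{1/2}$ for $q\geq7$, and that at most $3n$ primes have smaller norm. So $d_k\prod_{T}\abs{\pp}\leq V^{O(1)}$, and \eqref{eq:borel} with $\zeta_k(2)\leq\zeta(2)^n$ bounds $\covol(P\calE^1)$. Finally $[P\calE^1:\Gamma\cap P\calE^1]\leq[\Gamma^*:\Gamma]\ll V$, because covolumes of lattices are bounded below.
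\end{proof}

From now on, $\calE$ denotes the order attached to $\Gamma$ by this lemma. By Minkowski's lemma on integer matrices congruent to $1$ modulo $3$, the group $\calE^1(3)$ is torsion-free. We need the uniform spectral gap for congruence groups, which follows from Gelbart--Jacquet \cite{GJ} and the Jacquet--Langlands correspondence. See \cite{Vigneras} for $d=2$ and \cite{BurgerSarnak} for $d=3$, where the constant may be taken to be $3/4$.

\begin{thm}\label{thm:gap}
Let $I\subset3\calO_k$ be a non-zero ideal and let $X=\HH^d/\calE^1(I)$. If $f$ is a compactly supported Lipschitz function on $X$ with mean value $f_0$, then $\int_X\abs{\nabla f}^2\geq\frac3{16}\int_X(f-f_0)^2$.
\end{thm}

\section{Main tools: Geometric results}\label{sec:geometric}

\subsection{Short representatives of congruence classes}

Keep the notation of Lemma \ref{lem:size}. By the Margulis lemma we may fix $o\in\HH^d$ whose image in the manifold $\HH^d/\calE^1(3)$ has injectivity radius $\gg1$. By normality, the same holds for every point of the orbit $\calE^1o$. The following is the standard passage from a spectral gap to a distance bound (compare \cite{GM}).

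\begin{lem}\label{lem:lifts}
Let $I\subset3\calO_k$ be a non-zero ideal. Every coset of $\calE^1(I)$ in $\calE^1$ contains an element $x$ with $\dist(o,xo)\ll\log(V\abs{I})$.
\end{lem}

\begin{proof}
The manifold $X=\HH^d/\calE^1(I)$ has volume at most $V^{O(1)}\abs{I}^4$. Let $y\in X$ be the image of a point of $\calE^1o$, and let $v(r)$ be the volume of the $r$--ball about $y$. Then $v(1)\gg1$.

Suppose that $v(r+1)\leq\frac12\vol X$. Let $f$ equal $1$ on the $r$--ball, vanish outside the $(r+1)$--ball, and be linear in the distance to $y$ in between. By the Cauchy--Schwarz inequality, $\int(f-f_0)^2\geq\frac12\int f^2$. Theorem \ref{thm:gap} gives
\[ v(r+1)-v(r)\geq\int_X\abs{\nabla f}^2\geq\tfrac3{32}\,v(r). \]
Hence $v(R)>\frac12\vol X$ for some $R\ll\log(V\abs{I})$ independent of $y$. Any two such $R$--balls meet. So for each $x\in\calE^1$ the images of $o$ and $xo$ in $X$ are within distance $2R$, which is the assertion.
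\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Let $\Delta$ be the group of elements of $\calE^1(3)$ with image in $\Gamma$, and put $D=[\calE^1:\Delta]$. Since $[\calE^1:\calE^1(3)]\leq3^{4n_k}$, Lemma \ref{lem:size} gives $D\leq V^{O(1)}$.

Fix $\pp\in\Sigma$, with valuation $v$ and uniformizer $\varpi$. Choose $b\in a_\pp k_\pp^{\times2}$ with $v(b)\in\{1,2\}$. There is $Y\in\calE_\pp$ with $\tr Y=0$ and $Y^2=b$. Indeed, if $B_\pp$ is split we may take $Y=\left(\begin{smallmatrix}0&b/\varpi\\ \varpi&0\end{smallmatrix}\right)$ in a suitable basis, because the level is square-free. Otherwise the field $k_\pp(\sqrt b)$ embeds in $B_\pp$, and $\calE_\pp$ contains every integral element. For $s\in\calO_{k_\pp}$ put
\[ t_\pp(s)=(1+sY)(1-sY)^{-1}\in\calE_\pp^1. \]
Direct calculation gives
\begin{equation}\label{eq:cayley}
t_\pp(s)t_\pp(s')^{-1}=t_\pp\left(\frac{s-s'}{1-ss'b}\right),\qquad \tr^2t_\pp(s)-4=\frac{16s^2b}{(1-s^2b)^2}.
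\end{equation}
Let $\nu$ be the least integer with $\abs{\pp}^\nu>D$, and choose $s_{\pp,0},\dots,s_{\pp,D}\in\calO_{k_\pp}$ that are distinct modulo $\pp^\nu$. By \eqref{eq:cayley}, for $i\neq j$ the number
\[ \delta_{\pp,i,j}=\tr^2\left(t_\pp(s_{\pp,i})\,t_\pp(s_{\pp,j})^{-1}\right)-4 \]
lies in $a_\pp k_\pp^{\times2}$ and has valuation at most $4v(2)+2\nu$. Put $e_\pp=6v(2)+2\nu+1$. Every element of $1+4\pp\calO_{k_\pp}$ is a square, so every number congruent to $\delta_{\pp,i,j}$ modulo $\pp^{e_\pp}$ also lies in $a_\pp k_\pp^{\times2}$. Moreover $\abs{\pp}^{e_\pp}\leq2^{6n_k}D^2\abs{\pp}^3$.

Let $I=3\prod_{\pp\in\Sigma}\pp^{e_\pp}$. By strong approximation and Lemma \ref{lem:lifts}, there are $x_0,\dots,x_D\in\calE^1$ with
\[ x_i\equiv t_\pp(s_{\pp,i})\bmod\pp^{e_\pp}\calE_\pp\quad(\pp\in\Sigma),\qquad \dist(o,x_io)\ll\sum_{\pp\in\Sigma}\log(V\abs{\pp}). \]
Two of these $D+1$ elements lie in the same right coset of $\Delta$. Thus $\gamma=x_ix_j^{-1}\in\Delta$ for some $i\neq j$. For each $\pp\in\Sigma$ we have $\delta_\gamma\equiv\delta_{\pp,i,j}$ modulo $\pp^{e_\pp}$, so $\delta_\gamma\in a_\pp k_\pp^{\times2}$. In particular $\delta_\gamma\neq0$. Since $\Delta$ is discrete and torsion-free, $\gamma$ is loxodromic. Finally $\ell(\gamma)\leq\dist(o,x_io)+\dist(o,x_jo)$. \qed

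\section{Main tools: Algebraic results}\label{sec:algebraic}

In this section $d=3$. We consider two arithmetic lattices with data $(k,B,\calE)$ and $(k',B',\calE')$, and loxodromic elements $\gamma\in\calE^1$ and $\gamma'\in\calE'^1$ with eigenvalues $\lambda=\lambda_\gamma$ and $\lambda'=\lambda_{\gamma'}$. Let $\calG=\Gal(\overline{\Q}/\Q)$, where $\overline{\Q}\subset\C$. Write $\calG_K$ for the subgroup fixing a field $K$, and $\tau\in\calG$ for complex conjugation.

If $\ell(\gamma)/\ell(\gamma')\in\Q$, then after passing to powers we have
\begin{equation}\label{eq:same}
\lambda\bar\lambda=\lambda'\bar\lambda'.
\end{equation}
By Lemma \ref{lem:basic}(2), passing to powers changes neither $k_\gamma$ nor the square class of $\delta_\gamma$.

\subsection{Lengths over a common trace field}

The following is a form of \cite[Lemma 6.3]{CHLR}. We include a proof.

\begin{lem}\label{lem:samefield}
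If $k=k'$ and $\ell(\gamma)/\ell(\gamma')\in\Q$, then either $k_\gamma=k_{\gamma'}$, or $k=\bar k$ and $k_\gamma=\overline{k_{\gamma'}}$.
\end{lem}

\begin{proof}
Assume \eqref{eq:same} and $k_\gamma\neq k_{\gamma'}$. Choose $g\in\calG_k$ with $g\lambda=\lambda$ and $g\lambda'=1/\lambda'$. Applying $g$ to \eqref{eq:same} gives $\abs{g\bar\lambda'}/\abs{g\bar\lambda}=\abs{\lambda}^2$. By Lemma \ref{lem:basic}(1) this forces $\abs{g\bar\lambda'}=\abs{\lambda}$ and $\abs{g\bar\lambda}=\abs{\lambda}^{-1}$, so $g\tau|_k$ is not auxiliary. It differs from $g|_k$, which is the identity, so it equals $\tau|_k$. Hence $g\bar\lambda'=\bar\lambda'$ and $g\bar\lambda=1/\bar\lambda$.

The image of \eqref{eq:same} under $g$ is therefore $\lambda/\bar\lambda=\bar\lambda'/\lambda'$. Multiplying by \eqref{eq:same} gives $\lambda^2=\bar\lambda'^2$. This number is not real, since otherwise $k_\gamma=k_{\gamma'}$. So $\tr\gamma^2=\overline{\tr\gamma'^2}$ is not real, and by Lemma \ref{lem:basic}(3) it generates both $k$ and $\bar k$. The lemma follows.
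\end{proof}

\subsection{The root system of a geodesic}\label{sec:roots}

Put $n=n_k$, $F=k^+$ and $m=[k:F]\geq2$. Number the embeddings of $k$ as $\sigma_1,\dots,\sigma_n$, with $\sigma_1$ the identity and $\sigma_2=\tau$. Group the indices into \textbf{blocks} of size $m$ according to the restriction of $\sigma_j$ to $F$, and let the first block be $\{1,\dots,m\}$. No field lies strictly between $F$ and $k$, so $\calG_F$ acts primitively on the first block. It contains $\tau$, which acts as a transposition, so it acts as the full symmetric group. Consequently $\calG$ is transitive on pairs of distinct indices lying in a common block.

Let $\lambda_j$ be a root of $x^2-\sigma_j(\tr\gamma)x+1$, with $\lambda_1=\lambda$ and $\lambda_2=\bar\lambda$. Let $E=\Q^n$, with orthonormal basis $\epsilon_1,\dots,\epsilon_n$. If $g\in\calG$ and $g\sigma_i=\sigma_j$, then $g\lambda_i=\lambda_j^{\pm1}$, and we set $g\epsilon_i=\pm\epsilon_j$ with the same sign. This is an action of $\calG$ by signed permutations, and the linear map
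\[ \pi\colon E\to\overline{\Q}^\times\otimes_\Z\Q,\qquad \pi(\epsilon_j)=\lambda_j\otimes1, \]
is equivariant. Put $r=\epsilon_1+\epsilon_2$ and $\Phi=\pm\calG r$. Then $\pi(r)=\lambda\bar\lambda\otimes1$, and Lemma \ref{lem:basic}(1) gives
\begin{equation}\label{eq:functional}
\log\abs{\pi(x)}=\tfrac12\ell(\gamma)\langle x,r\rangle\qquad(x\in E).
\end{equation}
The element $\tau$ interchanges $\epsilon_1,\epsilon_2$ and negates the other $\epsilon_j$. So $-\tau$ is the reflection in $r$, and by conjugation $\Phi$ is stable under the reflection in each of its elements. Every element of $\Phi$ has the form $\pm\epsilon_i\pm\epsilon_j$ with $i\neq j$ in a common block, and every such pair $\{i,j\}$ occurs.

\begin{lem}\label{lem:roots}
If $\delta_\gamma\notin F^\times k^{\times2}$, then $\Phi$ contains all four vectors $\pm\epsilon_i\pm\epsilon_j$ for every pair $i\neq j$ in a common block. In this case $\Phi$ spans $E$ and $\pi$ is injective.
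\end{lem}

\begin{proof}
Suppose that the first claim fails. By transitivity, each pair then supports exactly two elements of $\Phi$. Put $\eta_1=\epsilon_1$, and for $2\leq j\leq m$ choose $\eta_j=\pm\epsilon_j$ with $\eta_1-\eta_j\in\Phi$. Applying reflections, we see that the elements of $\Phi$ supported on the first block are exactly the $\eta_i-\eta_j$ with $i\neq j$. The group $\calG_F$ preserves this set, so it preserves the orthogonal line spanned by $\eta_1+\dots+\eta_m$. It acts on that line through a character $g\mapsto g\sqrt a/\sqrt a$ with $a\in F^\times$. On $\calG_k$ this character is the sign by which $g$ acts on $\epsilon_1$, and hence on $\sqrt{\delta_\gamma}=\lambda-\lambda^{-1}$. Thus $\delta_\gamma\in ak^{\times2}$, a contradiction.

It follows that $\Phi$ spans $E$. If $\pi(x)=0$, then \eqref{eq:functional} gives $\langle gx,r\rangle=0$ for all $g\in\calG$, so $x=0$.
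\end{proof}

\subsection{Recovering the trace field}

Put $F'=k'^+$. Call $\delta\in k^\times$ \textbf{generic} if
\begin{itemize}
\item[(a)] $\delta\notin F^\times k^{\times2}$;
\item[(b)] when $m\in\{2,4\}$, $\Norm_{k/F}\delta$ is not a square in $F$;
\item[(c)] when $m=2$, $F(\sqrt{\Norm_{k/F}\delta})\neq FF'$.
\end{itemize}

\begin{prop}\label{prop:field}
If $n_{k'}\leq n_k$, $\delta_\gamma$ is generic and $\ell(\gamma)/\ell(\gamma')\in\Q$, then $k'=k$ or $k'=\bar k$.
\end{prop}

\begin{proof}
Assume \eqref{eq:same}, and let $E',\pi',r',\Phi'$ be the objects of \S\ref{sec:roots} for $\gamma'$. Then $\pi'(r')=\pi(r)$. By Lemma \ref{lem:roots}, the conjugates of this element span the $n$--dimensional space $\pi(E)$. So $\pi(E)\subset\pi'(E')$. As $\dim E'\leq n$, the map $\pi'$ is injective with image $\pi(E)$.

Thus $\theta=\pi^{-1}\pi'$ is an equivariant isomorphism with $\theta r'=r$. By \eqref{eq:functional}, $\langle\theta x,\theta y\rangle=\langle x,y\rangle$ when $y=r'$. By equivariance this holds for all $y\in\Phi'$, and $\Phi'=\theta^{-1}\Phi$ spans $E'$. So $\theta$ is an isometry. The standard basis of $E'$ is therefore carried to an orthonormal basis $u_1,\dots,u_n$ of $E$, which $\calG$ permutes up to sign. We have $r=u_1+u_2$, and every element of $\Phi$ has the form $\pm u_i\pm u_j$.

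Write $u_1=\sum a_j\epsilon_j$. Then $\sum a_j^2=1$ and $a_1+a_2=1$. By Lemma \ref{lem:roots}, $a_i\pm a_j\in\Z$ whenever $i\neq j$ lie in a common block. So on each block the $a_j$ all lie in $\Z$ or all lie in $\frac12+\Z$. There are two possibilities.

\textbf{Case 1.} $u_1\in\{\epsilon_1,\epsilon_2\}$. Then $\lambda'^N$ equals $\lambda^N$ or $\bar\lambda^N$ for some $N\geq1$. Since $\pi(\epsilon_1-\epsilon_2)\neq0$, the number $\lambda^N$ is not real, and so neither is $\tr\gamma^N$. Lemma \ref{lem:basic}(3) gives $k'\in\{k,\bar k\}$.

\textbf{Case 2.} Exactly four of the $a_j$ are non-zero, and they equal $\pm\frac12$. Their indices form a union of blocks, so $m\in\{2,4\}$. Also $a_1=a_2=\frac12$. We show that this case cannot occur. The number $w=\prod_{j\leq m}(\lambda_j-\lambda_j^{-1})$ is a square root of $\Norm_{k/F}\delta_\gamma$. An element of $\calG_F$ negates $w$ exactly when it changes an odd number of signs on the first block. By (b), some $g\in\calG_F$ does so.

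If $m=4$, then $gu_1$ and $u_1$ differ in an odd number of their four non-zero coordinates. So $\langle gu_1,u_1\rangle=\pm\frac12$, which is impossible because $gu_1=\pm u_j$ for some $j$.

Let $m=2$. Every element of $\calG_{F(w)}$ sends $r=u_1+u_2$ to $\pm r$. It therefore restricts to the identity or to $\tau$ on $k'$, and so it fixes $F'$. Thus $F'\subset F(w)$, and (c) gives $F'\subset F$. Next, all inner products between elements of $\Phi$ are even. Hence the blocks of $k'$ also have size two, since otherwise $\Phi'$ would contain two vectors whose supports share exactly one index. As $g$ fixes $F'$, it preserves the first block of $k'$, so $gr=\pm u_1\pm u_2$. But $g$ changes exactly one sign on the first block of $k$, so $gr=\pm(\epsilon_1-\epsilon_2)$. Therefore $a_1-a_2=\pm1$, a contradiction.
\end{proof}

\begin{lem}\label{lem:dyadic}
There are a non-empty set $\Sigma$ of at most four primes of $k$ above $2$, and non-squares $a_\pp\in k_\pp^\times$ for $\pp\in\Sigma$, such that every $\delta\in k^\times$ lying in $a_\pp k_\pp^{\times2}$ for all $\pp\in\Sigma$ is generic.
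\end{lem}

\begin{proof}
Fix a prime $\qq$ of $F$ above $2$. Recall that an extension of $\Q_2$ of degree $f$ has $2^{f+2}\geq8$ square classes.

Suppose that $m\notin\{2,4\}$, so that only (a) is required. If $k_\pp\neq F_\qq$ for some $\pp\mid\qq$, then $k_\pp$ has more square classes than $F_\qq$. Take $\Sigma=\{\pp\}$ and $a_\pp\notin F_\qq^\times k_\pp^{\times2}$. Otherwise there are two primes above $\qq$ with completion $F_\qq$, and we prescribe different non-trivial square classes at them.

Suppose that $m\in\{2,4\}$, so that (b) implies (a). Let $\Sigma$ consist of all primes above $\qq$. Then the square class of $\Norm_{k/F}\delta$ in $F_\qq$ is that of $\prod_{\pp\in\Sigma}\Norm_{k_\pp/F_\qq}a_\pp$. It suffices to make this class non-trivial and, if $FF'=F(\sqrt a)$ with $a\in F^\times$ and $m=2$, different from the class of $a$. By local class field theory, the norms from $k_\pp$ have index at most $[k_\pp:F_\qq]$ in $F_\qq^\times$.

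If some $\pp\in\Sigma$ has $[k_\pp:F_\qq]\leq2$, then the norms of its non-squares represent at least three square classes. Fix non-squares at the other primes and choose $a_\pp$ to avoid the two forbidden classes. Otherwise $m=4$ and $\Sigma=\{\pp\}$. The norms then have index at most $4$, so some $a_\pp$ has non-square norm.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The upper bound}

Let $M_i=\HH^d/\Gamma_i$ have data $(k_i,B_i,\calE_i)$, and put $R_i=\Ram_f(B_i)$. By Lemma \ref{lem:size}, the primes of $k_i$ that lie above $2$ or belong to $R_i$ have norm at most $V^{O(1)}$. In each case below we apply Theorem \ref{thm:local} to $\Gamma_1$ with at most four primes of norm $V^{O(1)}$. This gives a loxodromic $\gamma\in\calE_1^1$ with image in $\Gamma_1$ and $\ell(\gamma)\ll\log V$.

Suppose that $\ell(\gamma)$ is a rational multiple of the length of a closed geodesic of $M_2$. By Lemma \ref{lem:size}, there is then a loxodromic $\gamma'\in\calE_2^1$ with $\ell(\gamma)/\ell(\gamma')\in\Q$. In each case we derive a contradiction.

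\textbf{Case 1.} $d=2$. Suitable powers of $\gamma$ and $\gamma'$ have the same eigenvalues. Lemma \ref{lem:basic} then gives $k_1=k_2$ and $k_\gamma=k_{\gamma'}$. So if $k_1\neq k_2$, it suffices to prescribe any non-square at a prime above $2$. If $k_1=k_2$, then $R_1\neq R_2$, and by symmetry we may assume that there is $\pp\in R_2\smallsetminus R_1$. Take $\Sigma=\{\pp\}$ and $a_\pp=1$. Then $\pp$ splits in $k_\gamma$ but not in $k_{\gamma'}$, a contradiction.

\textbf{Case 2.} $d=3$ and $k_2\notin\{k_1,\bar k_1\}$. By symmetry assume that $n_{k_2}\leq n_{k_1}$. Use the local conditions of Lemma \ref{lem:dyadic} with $k=k_1$ and $k'=k_2$. Then $\delta_\gamma$ is generic, and Proposition \ref{prop:field} gives a contradiction.

\textbf{Case 3.} $d=3$ and $k_2\in\{k_1,\bar k_1\}$. Replacing $\Gamma_2$ by its complex conjugate if necessary, assume that $k_1=k_2=k$. By symmetry assume that $\#R_1\leq\#R_2$. Incommensurability gives $R_2\neq R_1$, so there is $\pp\in R_2\smallsetminus R_1$. If $k=\bar k$, it also gives $\bar R_2\neq R_1$, so there is $\qq\in\bar R_2\smallsetminus R_1$. If $k\neq\bar k$, put $\qq=\pp$. Take $\Sigma=\{\pp,\qq\}$ and $a_\pp=a_\qq=1$, so that both primes split in $k_\gamma$. The prime $\pp$ does not split in $k_{\gamma'}$, and when $k=\bar k$ the prime $\qq$ does not split in $\overline{k_{\gamma'}}$. This contradicts Lemma \ref{lem:samefield}. \qed

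\subsection{Proof of Proposition \ref{prop:sharp}}\label{sec:sharp}

Let $k=\Q$ if $d=2$ and $k=\Q(i)$ if $d=3$. Take the quaternion algebras over $\Q$ ramified at $\{2,5\}$ and at $\{2,13\}$, and extend scalars to $k$. As $5$ and $13$ split in $\Q(i)$, we obtain two division algebras defining different commensurability classes.

Fix a maximal order $\calO$ in either algebra, and let $p>13$ be prime. The closed manifold $\HH^d/\calO^1(p)$ has volume $\ll p^{3(d-1)}$. If $\gamma=1+py\neq1$ has norm one, then $\tr\gamma=2-p^2\nr y$, where $\nr y$ is a non-zero element of $\calO_k$. Hence $e^{\ell(\gamma)/2}+1\geq\abs{\tr\gamma}\geq p^2-2$. By Bertrand's postulate we may take $p\gg V^{1/(3(d-1))}$ while keeping both volumes at most $V$. \qed

\section{One arithmetic manifold: Proof of Theorem \ref{thm:one}}\label{sec:one}

\subsection{The upper bound}

Let $k$ be the trace field of $M_1$, put $n=n_k\ll\log V$, and write $M_2=\HH^d/\Gamma_2$. Call $g\in\Gamma_2$ \textbf{admissible} if $\tr^2g\in\calO_k$ and $\sigma(\tr^2g)\in[0,4]$ for every auxiliary embedding $\sigma$ of $k$. Every element of $\pi_1(M_1)$ has these two properties, and the (complex) length of an element determines $\tr^2$. So under the hypothesis of Theorem \ref{thm:one}(1), every $g\in\Gamma_2$ with $\ell(g)\leq CV$ is admissible.

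The next lemma is a finite form of the arithmeticity criterion of Takeuchi and Maclachlan--Reid \cite[\S8.3]{MR}.

\begin{lem}\label{lem:test}
Let $g_1,\dots,g_s\in\Gamma_2$ generate a non-abelian group $\Theta$, and suppose that all words of length at most four in the $g_i^{\pm1}$ are admissible. Then the group $\Theta^{(2)}$ generated by the squares in $\Theta$ lies in an arithmetic lattice with trace field $k$.
\end{lem}

\begin{proof}
Lift elements to matrices of determinant one. No trace vanishes, as $\Gamma_2$ is torsion-free. Put $\hat g=(\tr g)g$. The identity $\tr(gh)+\tr(gh^{-1})=\tr g\tr h$ gives
\begin{equation}\label{eq:hat}
2\tr(\hat g\hat h)=\tr^2g\,\tr^2h+\tr^2(gh)-\tr^2(gh^{-1}).
\end{equation}
Let $a,b$ be two of the generators that do not commute. They have no common fixed point at infinity, so $1,\hat a,\hat b,\hat a\hat b$ is a basis of $\MM(2,\C)$. By \eqref{eq:hat} their $k$--span is a quaternion algebra $A$, and $\hat a\hat b\in k^\times\widehat{ab}$. By \eqref{eq:hat} again, $\tr(\hat g_ix)\in k$ for $x=1,\hat a,\hat b,\widehat{ab}$. The trace form is non-degenerate, so $\hat g_i\in A$. Thus $\Theta\subset PA^\times$.

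The elements $2\hat a-\tr\hat a$ and $\hat a\hat b-\hat b\hat a$ anticommute, and their squares are
\[ \tr^2a\,(\tr^2a-4)\qquad\text{and}\qquad\tr^2a\,\tr^2b\,(\tr[a,b]-2). \]
Both are non-zero. By admissibility both are negative at every auxiliary embedding, so $A$ is ramified there.

If $A$ splits at a prime $\pp$, then an element of $PA^\times$ fixes a point of the Bruhat--Tits tree exactly when $\tr^2/\nr$ is integral at $\pp$. The $g_i$ and their pairwise products therefore have fixed points. By Serre's lemma \cite[\S I.6.5]{Serre}, so does $\Theta$. At the ramified primes integrality is automatic. Hence $\Theta^{(2)}$ is the image of a non-elementary subgroup of $A^1$ with integral traces. The $\calO_k$--span of such a group is an order $\calO$, and $\Theta^{(2)}\subset P\calO^1$.
\end{proof}

For surfaces we use the arithmetic Margulis lemma of Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR} in the following form. There is an absolute $\eta>0$ such that, in an arithmetic Fuchsian group with trace field of degree $n$, the elements moving a given point by at most $\eta n$ generate a virtually nilpotent group.

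\begin{lem}\label{lem:generators}
If $C$ is large enough, then $\Gamma_2$ is generated by elements that move a common point by $O(V)$. The implied constant does not depend on $C$.
\end{lem}

\begin{proof}
If $d=3$, the thick part of $M_2$ is connected, carries the fundamental group, and is covered by $O(V)$ embedded balls of a fixed radius. A spanning tree in the nerve of this cover gives generating loops of length $O(V)$.

Let $d=2$. It suffices to show that $M_2$ has diameter $O(V)$. If $g\neq1$ is admissible, taking the norm of $\tr^2g-4$ gives $1\leq4^n\sinh^2(\ell(g)/2)$. So the systole of $M_2$ is $\gg2^{-n}$, and every point is within distance $O(n)$ of the thick part.

Let $y\in\HH^2$ lie above the thick part. Suppose that non-commuting $a,b\in\Gamma_2$ both move $y$ by at most $\eta n/2$. As $n\ll\log V$, Lemma \ref{lem:test} applies to $a,b$. Then $a^2,b^2$ contradict the arithmetic Margulis lemma. Hence the elements moving $y$ by at most $\eta n/2$ generate a cyclic group $Z$. The balls of radius $\eta n/4$ about the images of $y$ in $M_2$ and in $\HH^2/Z$ thus have the same area. In $\HH^2/Z$ the injectivity radius is $\gg1$ at $y$, and it does not decrease along the ray from $y$ leading away from the axis of $Z$ (any ray, if $Z$ is trivial). So this area is $\gg n$.

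It follows that, for an absolute constant $C_1$, every ball of radius $C_1n$ in $M_2$ has area $\gg n$. Placing disjoint such balls along a minimizing geodesic shows that the diameter is $O(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}(1)]
For $C$ large enough, all words of length at most four in the generators of Lemma \ref{lem:generators} are admissible. By Lemma \ref{lem:test}, the lattice $\Gamma_2^{(2)}$ lies in an arithmetic lattice. So $M_2$ is arithmetic, and Theorem \ref{thm:main} shows that it is commensurable with $M_1$.
\end{proof}

\subsection{The lower bound}

We borrow from Futer--Millichap \cite{FM} the idea of mutating in the middle of a long neck. Here the neck is a chain of pieces cut from an arithmetic manifold, and the mutation is chosen to destroy the integrality of traces.

\subsubsection{Setup}

Let $k$ be as in \S\ref{sec:sharp}, let $B_0/\Q$ be ramified at $\{2,5\}$, and let $\calO$ be a maximal order of the division algebra $B=B_0\otimes k$. There are a torsion-free subgroup $\Lambda<P\calO^1$ of finite index and a hyperplane $H\subset\HH^d$, with stabilizer $S<\Lambda$, such that
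\begin{itemize}
\item $H/S$ is a closed, orientable, embedded hypersurface in $N=\HH^d/\Lambda$;
\item there is a retraction $\rho\colon\Lambda\to S$.
\end{itemize}
For $d=2$, use any simple non-separating closed geodesic. For $d=3$, let $H$ be the plane preserved by $B_0^\times$. Geometrically finite subgroups of closed hyperbolic 3--manifold groups are retracts of finite index subgroups \cite{Agol}, \cite{CDW} (see \cite{BHW} for the arithmetic case at hand). In particular they are separable, so Scott's criterion \cite{Scott} gives the embedding in a further finite cover.

Because of the retraction, $H/S$ is non-zero in rational homology. So it is non-separating, and the same is true of each component of its preimage in a finite cover.

Let $\Pi<\Lambda$ be the fundamental group of $N$ cut along $H/S$, based so that $S<\Pi$. The group $\Pi$ is non-elementary and strictly larger than $S$. Hence its normal subgroup $K=\Pi\cap\ker\rho$ is non-trivial, and so non-elementary. The preimage $\tilde K\subset\calO^1$ therefore spans $B$ over $k$. Choose an integer $q\geq1$ such that the $\calO_k$--span of $\tilde K$ contains $q\calO$.

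\subsubsection{The involution}

Each point of $H$ determines an involution of $\HH^d$ that preserves both sides of $H$ and acts on $H$ as the reflection through that point. Those represented by elements of $B^\times$ are dense in this family. For $d=3$ they include the pure quaternions of positive norm in $B_0$. For $d=2$ they include the pure quaternions of negative norm that anticommute with the pure part of a generator of $S$.

Since $\calO_k$ is discrete in $\C$, the condition
\begin{equation}\label{eq:integral}
q^2\tr(x\phi y\phi^{-1})\in\calO_k\qquad\text{for all }x,y\in\calO
\end{equation}
defines a closed discrete set of elements $\phi\in\PGL(2,\C)$. So we may fix one of the above involutions $\phi\in PB^\times$ for which \eqref{eq:integral} fails.

\subsubsection{The manifolds}

Put
\[ \Lambda_0=\Lambda\cap\phi\Lambda\phi^{-1},\qquad S_0=S\cap\Lambda_0,\qquad \Lambda_1=\rho^{-1}(S_0). \]
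Both $\Lambda_0$ and $\Lambda_1$ have finite index in $\Lambda$, and the stabilizer of $H$ in each is $S_0$. Let $W_i$ be the connected manifold obtained by cutting $\HH^d/\Lambda_i$ along $H/S_0$. Each $W_i$ has two boundary components, both identified with $H/S_0$. As $\phi$ normalizes $\Lambda_0$, it induces an isometry of $W_0$ that acts on each boundary component as it acts on $H/S_0$. Also $\pi_1(W_1)$ contains $K$.

For $j\geq1$, let $Q$ be the chain formed from $j$ copies of $W_0$, one copy of $W_1$, and $j$ more copies of $W_0$, glued end to end by the identity of $H/S_0$. Form $M_1$ by gluing two copies of $Q$ in a cycle, using the identity at both seams. Form $M_2$ in the same way, using $\phi$ at both seams. Both are closed orientable hyperbolic manifolds; when $d=2$ the map $\phi$ reverses orientation, but it is used twice. Their common volume is
\[ V=2\vol W_1+4j\vol W_0. \]
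The maps $W_i\to N$ fit together to give a covering $M_1\to N$, so $M_1$ is arithmetic.

\begin{proof}[Proof of Theorem \ref{thm:one}(2)]
Let $w>0$ be the distance between the two boundary components of $W_0$. A closed geodesic of length less than $jw$ in $M_1$ or $M_2$ either misses the seams, or meets one seam and stays in the surrounding chain of $2j$ copies of $W_0$. Geodesics of the first kind lie in the copies of $Q$, which are common to both manifolds. The chains surrounding corresponding seams are isometric, by the identity on one half and $\phi$ on the other. When $d=3$ this isometry preserves orientation. So the (complex) length spectra agree below $jw$, and $jw\gg V$.

Now develop $M_2$ starting from one seam, lifted to $H$. The two adjacent copies of $Q$ show that $\pi_1(M_2)$ contains $sKs^{-1}$ and $\phi tKt^{-1}\phi^{-1}$ for some $s,t\in\Lambda$. If $M_2$ were arithmetic, all of its traces would be algebraic integers. We would then have
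\[ \tr\left(sxs^{-1}\,\phi\,tyt^{-1}\,\phi^{-1}\right)\in\calO_k \]
for all $x,y\in\tilde K$, and by bilinearity for all $x,y\in q\calO$. Since $s$ and $t$ normalize $\calO$, this is \eqref{eq:integral}, contrary to the choice of $\phi$. Hence $M_2$ is not arithmetic, and letting $j\to\infty$ completes the proof.
\end{proof}

\end{document}
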